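\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\ok}{\overline{k}}
\newcommand{\s}{\mathrm{s}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
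\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cores}{Cores}
\DeclareMathOperator{\bPic}{\mathbf{Pic}}

\begin{document}

\title{Rationality over separably closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over every imperfect separably closed field, there is a smooth projective variety which is geometrically rational but not stably rational. Coombes' theorem on rational surfaces therefore fails in higher dimension, in every positive characteristic. More precisely, given any finite purely inseparable extension $l/k$, we construct a smooth projective separably unirational variety over~$k$ that is rational over exactly those extensions of~$k$ which contain~$l$. This answers two existence questions of Benoist and Wittenberg.
\end{abstract}

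\maketitle

\section*{Introduction}

Let $k$ be a field of characteristic $p>0$, with separable closure $k_\s$ and algebraic closure~$\ok$. Coombes \cite{Coo88} proved that a smooth projective surface over~$k$ which is $\ok$-rational is already $k_\s$-rational. Benoist and Wittenberg \cite[Remark~4.15~(v)]{BW23} raised the question of whether this can fail in higher dimension. We show that it fails as soon as $k_\s\neq\ok$.

\begin{thmi}[Theorem \ref{thsep}]
\label{mainA}
Over every imperfect separably closed field $k$, there exists a smooth projective variety which is $\ok$-rational but not stably $k$-rational.
\end{thmi}

The difficulty lies in obtaining a variety that is both smooth and projective. Irrational forms of the affine line are classical \cite{Rus70}, and Oguiso and Schr\"oer \cite{OS22} have found regular projective $\ok$-rational hypersurfaces that are not even $k$-unirational. The former are not projective and the latter are not smooth.

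The closest earlier result is \cite[Theorem~B]{BW23}. For $\kappa$ algebraically closed of characteristic~$2$, it provides smooth projective threefolds over $\kappa(\!(t)\!)$ which have a rational point, are irrational, and become rational over a purely inseparable extension. These threefolds also become rational over a separable extension. No example of this kind was obtained there for odd~$p$, and their existence for all $p\geq5$ is posed as an open problem in \cite[Remark~4.15~(iv)]{BW23}. Our main result solves this problem, and shows that the ground field and the extension can both be prescribed.

\begin{thmi}[Theorem \ref{thfield}]
\label{mainB}
Let $l/k$ be a finite purely inseparable field extension. There exists a smooth projective separably $k$-unirational variety $X$ such that, for every field extension $L/k$, the following are equivalent:
\begin{enumerate}[(i)]
\item the field $l$ embeds in $L$ over $k$;
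\item the variety $X_L$ is $L$-rational;
\item the variety $X_L$ is stably $L$-rational;
\item the variety $X_L$ is universally $\CH_0$-trivial.
\end{enumerate}
\end{thmi}

Our examples have large dimension: those of Theorem~\ref{mainA} exist in all dimensions $\geq 9p^2+2$. We do not settle the variants of these questions for threefolds.

\vspace{1em}

Most obstructions to the rationality of a $\ok$-rational variety disappear when $k$ is separably closed. There is no Galois action to exploit. Torsors under smooth groups, such as the intermediate Jacobian torsors of \cite{BW23}, are trivial. Nor does an inseparable extension survive a degeneration, since every non-trivial valuation of~$k$ has an algebraically closed residue field. We therefore exhibit an invariant on~$X$ itself: a non-zero class in the unramified cohomology group $H^3_\nr(X,\Z/p(2))$.

This class is made from a Brauer class. If $S$ is a smooth projective variety over~$k=k_\s$, the kernel of $\Br(S)\to\Br(S_{\ok})$ is governed by the flat cohomology of the Picard scheme of $S$ (see \cite[III, \S5]{Gro68}), and may be non-zero if this scheme is not smooth. Such an~$S$ is never $\ok$-rational. The next theorem allows us to transport its Brauer classes to varieties that are.

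\begin{thmi}[Theorem \ref{thcrit}]
\label{mainC}
Let $S$ be a smooth projective connected variety over a separably closed field $k$ of characteristic $p$. Assume that the quotient of $S$ by a finite abelian group of order prime to $p$ is $k$-rational. Let $\alpha\in\Br(S)[p]$. There exists a smooth projective variety $X$ over $k$ such that, for every extension $L/k$, the variety $X_L$ is $L$-rational if $\alpha_L=0$, and is not universally $\CH_0$-trivial if $\alpha_L\neq0$.
\end{thmi}

To prove Theorem~\ref{mainC}, we represent $\alpha$ by an Azumaya algebra and consider the fibration $Y\to S$ given by a reduced norm equation $\Nrd(\xi)=g(u)g'(u)$. It is birationally trivial when $\alpha=0$. Otherwise $\alpha\cdot\{g(u)\}$ is a non-zero unramified class on~$Y$. Producing an unramified class from one half of a symbol is the method of Artin and Mumford \cite{AM72}. It was carried over to degree~$3$ by Colliot-Th\'el\`ene and Ojanguren \cite{CTO89}, and applied to geometrically rational varieties over finite fields by Pirutka \cite{Pir11}. We then take the Weil restriction of $Y$ along the quotient map of~$S$, which makes the base rational without destroying the class. As the quotient is tame, Bergh's destackification theorem \cite{Ber17} yields a smooth projective model.

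It remains to find a pair $(S,\alpha)$ to which Theorem~\ref{mainC} applies. We start from the cyclic algebra $[tx^{p^{e-1}},x)$ over $k(x)$, which splits if and only if $t\in k$ is a $p^e$-th power. It is wildly ramified at $x=\infty$. We absorb this ramification in a multiple fibre of a surface $S\to\bP^1_k$, obtained by dividing a product of two curves by a free action of a $p$-group. The model for this is Igusa's surface with a non-reduced Picard scheme \cite{Igu55}. The curves can be chosen so that $S$ has a rational tame quotient.

\vspace{1em}

Section~\ref{sec1} recalls the facts about mod $p$ cohomology that we use. Theorem~\ref{mainC} is proved in Section~\ref{sec2}. The surface $S$ is constructed in Section~\ref{sec3}, which is independent of Section~\ref{sec2}. In Section~\ref{sec4}, we deduce Theorems~\ref{mainA} and~\ref{mainB}, and give an application to families of rational varieties over algebraically closed fields (Corollary~\ref{corfam}).

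\subsection*{Notation and conventions}

All fields have characteristic $p>0$. Differential forms are absolute, that is, taken over~$\F_p$. The group $\Br(S)$ is the group of classes of Azumaya algebras on~$S$. If $S$ is regular and integral, it injects into the Brauer group of the function field of~$S$.

A geometrically integral variety $X$ over $k$ is \emph{separably $k$-unirational} if it receives a dominant separable rational map from an affine space over~$k$. One may then take this affine space to be of dimension $\dim(X)$ \cite[Lemma~4.9]{BW23}. A smooth projective variety $X$ over $k$ is \emph{universally $\CH_0$-trivial} if $\deg:\CH_0(X_L)\to\Z$ is bijective for all extensions $L/k$. Stably rational, and more generally retract rational, smooth projective varieties have this property \cite[Lemme~1.5]{CTP16}.

If $K/F$ is a finite separable extension, the Weil restriction $\Res_{K/F}$ takes affine spaces to affine spaces and becomes a product of conjugates over $F_\s$. It therefore preserves smoothness, projectivity, rationality and separable unirationality.

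\section{Cohomology in characteristic $p$}
\label{sec1}

The results of this section are known. We state them in the form that we need.

\subsection{Cyclic algebras}
\label{parcyclic}

Let $F$ be a field. For $a\in F$ and $b\in F^*$, we denote by $[a,b)$ the cyclic algebra of degree $p$ associated with $F[w]/(w^p-w-a)$ and with~$b$, as well as its class in $\Br(F)[p]$. This class vanishes if and only if $b$ is a norm from $F[w]/(w^p-w-a)$. It is additive in $a$ and multiplicative in $b$, and
\begin{equation}
\label{relations}
[a^p,b)=[a,b),\qquad [b,b)=0.
\end{equation}
There is a group homomorphism $\theta:\Omega^1_F\to\Br(F)[p]$ which vanishes on exact forms and satisfies $\theta(a\,db/b)=[a,b)$ (see \cite[\S9.2]{GS06}).

\begin{lem}
\label{lemregular}
Let $R$ be a discrete valuation ring with fraction field $F$. Then $\theta$ sends the image of $\Omega^1_R$ into $\Br(R)$.
\end{lem}

\begin{proof}
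Let $a,b\in R$. To study $a\,db$, we may replace $b$ with $1+b$, hence assume that $b\in R^*$. Then $\theta(a\,db)=[ab,b)$ is the class of a cyclic Azumaya algebra over~$R$.
\end{proof}

\subsection{Unramified cohomology}

We write $H^3(F)$ for Kato's cohomology group $H^3(F,\Z/p(2))=H^1_{\et}(F,\Omega^2_{\log})$. If $V$ is a smooth variety over a field $k$, we let $H^3_\nr(V)$ be the group of global sections of the Zariski sheaf on $V$ associated with $U\mapsto H^1_{\et}(U,\Omega^2_{\log})$.

As $\Omega^1_{\log}=\Gm/p$, a class $\alpha\in\Br(V)[p]$ lifts to $H^1_{\et}(V,\Omega^1_{\log})$, and any two lifts agree Zariski-locally. Multiplying a lift by $dg/g$, for $g\in\sO(V)^*$, thus defines a class $\alpha\cdot\{g\}\in H^3_\nr(V)$. This product is bilinear and compatible with pull-backs. We use the same notation over fields.

\begin{thm}
\label{thnr}
Let $k$ be a field, possibly imperfect.
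\begin{enumerate}[(i)]
\item If $V$ is smooth and connected over $k$, then $H^3_\nr(V)\to H^3(k(V))$ is injective.
\item The functor $H^3_\nr$ is a presheaf with transfers: it is contravariant with respect to finite correspondences between smooth varieties over $k$.
\item If $V$ is smooth, projective and universally $\CH_0$-trivial over $k$, then the map $H^3(k)\to H^3_\nr(V)$ is bijective.
\end{enumerate}
\end{thm}

Assertion (i) is part of the Gersten conjecture for $\Omega^2_{\log}$ \cite{GS88,Shi07}. For (ii) and~(iii), see \cite[Proposition~1.3 and Theorem~1.4]{KOY22}. Assertion (iii) was first proved by Binda, R\"ulling and Saito \cite{BRS22} and by Otabe \cite{Ota23}.

\begin{lem}
\label{lemresidue}
Let $K$ be a field, let $\alpha\in\Br(K)[p]$ be non-zero and let $g\in K(u)^*$. If $\alpha\cdot\{g\}=0$ in $H^3(K(u))$, the order of $g$ at every $c\in K$ is divisible by~$p$.
\end{lem}

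\begin{proof}
Set $\pi=u-c$ and write $g=\pi^ibh$ with $b\in K^*$ and $h\in1+\pi K[[\pi]]$. If $K'/K$ is a finite separable extension splitting $\alpha$, then $h$ is a norm from $K'(\!(\pi)\!)$, so that $\alpha\cdot\{h\}=0$ by the projection formula. Hence $\alpha\cdot\{b\}+i\alpha\cdot\{\pi\}=0$ in $H^3(K(\!(\pi)\!))$. By \cite[Theorem~3]{Kat82}, the map
\[
H^3(K)\oplus\Br(K)[p]\to H^3(K(\!(\pi)\!)),\qquad(\delta,\beta)\mapsto\delta+\beta\cdot\{\pi\},
\]
is injective. Thus $i\alpha=0$.
\end{proof}

\subsection{Reduced norms}

\begin{prop}
\label{propRost}
Let $A$ be a central simple algebra of degree $n\geq2$ over a field $F$, whose class $\alpha$ is killed by $p$. Let $c\in F^*$ and let $T\subset\GL_1(A)$ be the variety with equation $\Nrd(\xi)=c$. The kernel of $H^3(F)\to H^3(F(T))$ is cyclic and contains $\alpha\cdot\{c\}$.
\end{prop}

\begin{proof}
The variety $T$ is a torsor under $\SL_1(A)$. For any torsor $T$ under an absolutely simple simply connected group, the kernel of
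\[
H^3(F,\Q/\Z(2))\to H^3(F(T),\Q/\Z(2))
\]
is cyclic, generated by the Rost invariant of $T$ \cite[\S9, Theorems~9.3 and~9.10]{Mer03}. This theorem goes back to Suslin \cite{Sus91} for $\SL_1(A)$, and it includes the $p$-primary part thanks to the work of Kahn \cite{Kah96}. The group $H^3(F)$ is the $p$-torsion subgroup of $H^3(F,\Q/\Z(2))$, by the Bloch--Gabber--Kato theorem \cite[\S2]{BK86}. The first assertion follows.

The generic point $\xi\in A\otimes_FF(T)$ of $T$ has a separable reduced characteristic polynomial, as one checks over $\overline F$. It thus generates an \'etale subalgebra $E$ of degree~$n$. This subalgebra splits $A$, and $c=N_{E/F(T)}(\xi)$. Over $F(T)$, we therefore have $\alpha\cdot\{c\}=\Cores_{E/F(T)}(\alpha_E\cdot\{\xi\})=0$.
\end{proof}

\section{Brauer classes as rationality criteria}
\label{sec2}

In this section, the field $k$ is separably closed.

\subsection{Main statement}

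\begin{thm}
\label{thcrit}
Let $S$ be a smooth projective connected variety over $k$. Let $\Gamma$ be a finite abelian group of order prime to $p$ acting faithfully on $S$, such that $S/\Gamma$ is $k$-rational. Let $\sA$ be an Azumaya algebra of degree $n\geq2$ on $S$ whose class $\alpha$ is killed by~$p$. There exists a smooth projective connected variety $X$ over $k$, of dimension $\dim(S)+|\Gamma|n^2$, with the following properties.
\begin{enumerate}[(i)]
\item If $L/k$ is an extension such that $\alpha_L=0$ in $\Br(S_L)$, then $X_L$ is $L$-rational.
\item If $L/k$ is an extension such that $\alpha_L\neq0$, then $H^3(L)\to H^3_\nr(X_L)$ is not surjective, and $X_L$ is not universally $\CH_0$-trivial.
\item If the generic fibre of $\sA$ is a cyclic algebra $[a,b)$, then $X$ is separably $k$-unirational.
\end{enumerate}
\end{thm}

We construct an auxiliary fibration $Y\to S$ in \S\ref{parY} and study it in \S\ref{parYprop}. The variety $X$ is defined in \S\ref{parX}, and Theorem~\ref{thcrit} is proved in \S\ref{parproof}. Throughout, we set $K=k(S)$ and let $A$ be the generic fibre of $\sA$.

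\subsection{A reduced norm equation}
\label{parY}

\begin{lem}
\label{lemcompact}
There exists a smooth projective $\GL_n\times\GL_n$-equivariant compactification $M$ of $\GL_n$ over $k$ to which the determinant extends as a morphism $\det:M\to\bP^1_k$. This morphism is smooth above $\Gm$.
\end{lem}

\begin{proof}
Kausz \cite[\S1 and Corollary~4.2]{Kau00} constructed a smooth projective equivariant compactification of $\GL_n$ whose boundary is a simple normal crossings divisor $\sum\Delta_i$. Write $\sum m_i\Delta_i$ for the divisor of $\det$. Say that a pair $(i,j)$ is \emph{bad}, of weight $m_i-m_j$, if $m_i>0>m_j$ and $\Delta_i\cap\Delta_j\neq\varnothing$. If there is no bad pair, then $\det$ is a morphism to~$\bP^1_k$.

Otherwise, choose a bad pair $(i,j)$ of maximal weight and blow up the smooth invariant subvariety $\Delta_i\cap\Delta_j$. This separates $\Delta_i$ from $\Delta_j$, and the boundary still has simple normal crossings. Any new bad pair consists of the exceptional divisor, of multiplicity $m_i+m_j$, and of some $\Delta_h$ that met $\Delta_i\cap\Delta_j$. If $m_h<0$, its weight is $m_i+m_j-m_h<m_i-m_h\leq m_i-m_j$. The case $m_h>0$ is symmetric. Thus either the maximal weight drops, or the number of bad pairs of that weight drops. After finitely many steps, we obtain $M$.

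Left multiplication by the matrices $\mathrm{diag}(\lambda,1,\dots,1)$ gives an isomorphism $\Gm\times\det^{-1}(1)\simeq\det^{-1}(\Gm)$ over $\Gm$. As $M$ is smooth, so is $\det^{-1}(1)$. The last assertion follows.
\end{proof}

Fix pairwise distinct elements $c_1,\dots,c_4\in k$ and set
\[
g(u)=\frac{u-c_1}{u-c_2},\qquad g'(u)=\frac{u-c_3}{u-c_4},\qquad f=gg'.
\]
The morphism $f:\bP^1_k\to\bP^1_k$ is \'etale above $0$ and $\infty$, and $f(\infty)=g(\infty)=1$. Define
\[
Y_0=\{(\xi,u)\in M\times\bP^1_k\ ;\ \det(\xi)=f(u)\}.
\]
The projection $Y_0\to\bP^1_k$ is smooth where $f(u)\notin\{0,\infty\}$, and the projection $Y_0\to M$ is \'etale at the other points. Hence $Y_0$ is smooth. As $Y_0\to M$ is flat, the inverse image of $\GL_n$ is dense in $Y_0$. This inverse image is isomorphic to $\SL_n\times(\bP^1_k\setminus\{c_1,\dots,c_4\})$, so $Y_0$ is connected and rational, of dimension~$n^2$.

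The group $\PGL_n$ acts on $Y_0$ by conjugating $\xi$. We let
\[
\rho:Y\to S
\]
be the twist of $Y_0\times S$ by the $\PGL_n$-torsor associated with $\sA$. Since $Y_0$ carries an ample $\PGL_n$-linearized line bundle, $\rho$ is a smooth projective morphism. The invariant function $u$ induces a morphism $u:Y\to\bP^1_k$. The fixed point $(1,\infty)\in Y_0(k)$ induces a section $\varepsilon:S\to Y$ of $\rho$, along which $u=\infty$. The generic fibre $Y_K$ of $\rho$ is birational to the subvariety of $\GL_1(A)\times\bA^1_K$ with equation
\begin{equation}
\label{eqY}
\Nrd(\xi)=f(u).
\end{equation}

\subsection{Properties of $Y$}
\label{parYprop}

\begin{prop}
\label{propY}
Let $L/k$ be a field extension.
\begin{enumerate}[(i)]
\item If $\alpha_L=0$, the generic fibre of $Y_L\to S_L$ is $L(S)$-rational.
\item If $\alpha_L\neq0$, there exists a non-zero class $\gamma\in H^3_\nr(Y_L)$ with $\varepsilon^*\gamma=0$.
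\end{enumerate}
\end{prop}

\begin{proof}
In case (i), the generic fibre is isomorphic to $(Y_0)_{L(S)}$, which is rational.

Let us prove (ii). Set $F=L(S)(u)$. The field $L(Y)$ is the function field of the variety defined over $F$ by \eqref{eqY}. By Proposition~\ref{propRost}, the kernel $N$ of the map $H^3(F)\to H^3(L(Y))$ is cyclic and contains $\alpha\cdot\{g\}+\alpha\cdot\{g'\}$.

Cover $Y_L$ by the two open subsets $U=\{u\neq c_1,c_2\}$ and $U'=\{u\neq c_3,c_4\}$. The classes $\alpha\cdot\{g\}\in H^3_\nr(U)$ and $-\alpha\cdot\{g'\}\in H^3_\nr(U')$ agree at the generic point. By Theorem~\ref{thnr}~(i), they agree on $U\cap U'$, hence glue to a class $\gamma\in H^3_\nr(Y_L)$. The section $\varepsilon$ takes its values in $U$, and $\varepsilon^*\gamma=\alpha\cdot\{g(\infty)\}=0$.

If $\gamma$ were zero, then $N$ would contain both $\alpha\cdot\{g\}$ and $\alpha\cdot\{g'\}$. Now $\alpha$ is non-zero in $\Br(L(S))$. Lemma~\ref{lemresidue}, applied to the functions $g^ig'^j$ at $c_1$ and at $c_3$, shows that these two elements of $H^3(F)$ are linearly independent over~$\F_p$. They cannot both lie in the cyclic group $N$.
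\end{proof}

\begin{lem}
\label{lemunirat}
If $A=[a,b)$, then $Y_K$ is separably $K$-unirational.
\end{lem}

\begin{proof}
The algebra $A$ contains an element $w$ with reduced characteristic polynomial $\Nrd(v-w)=v^p-v-a$. Choose $\lambda_i\in k$ with $\lambda_i^p-\lambda_i=c_i$. After the \'etale base change $u=v^p-v-a$, we have $u-c_i=\Nrd(v-\lambda_i-w)$ for all $i$, so that $f(u)$ becomes a reduced norm. The pull-back of \eqref{eqY} to the $v$-line is thus birational to $\SL_1(A)\times\bA^1_K$, and it dominates $Y_K$ separably.

As $\GL_1(A)$ is $K$-rational, it remains to see that the commutator map $\GL_1(A)^2\to\SL_1(A)$ is generically smooth. We may assume that $A$ is a matrix algebra. Up to left and right translations, the differential of this map at $(\xi,\eta)$ is
\[
(P,Q)\mapsto(\eta^{-1}P\eta-P)+(Q-\xi^{-1}Q\xi).
\]
The orthogonal of its image for the trace form is the common centralizer of $\xi$ and~$\eta$. For general $(\xi,\eta)$, this centralizer consists of scalars, so the rank is $n^2-1$.
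\end{proof}

\subsection{Tame Weil restriction}
\label{parX}

Define
\[
W=\Big\{(y_\sigma)\in\prod_{\sigma\in\Gamma}Y\ ;\ \rho(y_\sigma)=\sigma(\rho(y_1))\text{ for all }\sigma\in\Gamma\Big\},
\]
with projections $\pr_\sigma:W\to Y$. The morphism $\rho\circ\pr_1:W\to S$ is the fibre product over $S$ of the pull-backs $\sigma^*Y$. Hence $W$ is smooth, projective and connected, of dimension $\dim(S)+|\Gamma|n^2$. We let $\tau\in\Gamma$ act on $W$ by $(y_\sigma)_\sigma\mapsto(y_{\sigma\tau})_\sigma$. Then $\pr_1\circ\tau=\pr_\tau$, and $W\to S$ is equivariant. By Galois descent, the generic fibre of $W/\Gamma\to S/\Gamma$ is
\begin{equation}
\label{eqRes}
\Res_{K/K^\Gamma}(Y_K).
\end{equation}

\begin{lem}
\label{lemresol}
There exist a smooth projective variety $X$ over $k$ and a birational morphism $X\to W/\Gamma$.
\end{lem}

\begin{proof}
The stack $[W/\Gamma]$ is smooth and tame over $k$, with diagonalizable stabilizers. By \cite[Theorem~1.2]{Ber17}, which holds over any quasi-compact base, a sequence of blow-ups with smooth centres and of root constructions along smooth divisors turns it into a stack whose coarse space $X$ is smooth over~$k$. A root construction does not change the coarse space. Blowing up an ideal $I$ on a tame stack with coarse map $c$ replaces the coarse space with $\Proj\big(\bigoplus_{i\geq 0}c_*I^i\big)$. The birational morphism $X\to W/\Gamma$ is therefore projective.
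\end{proof}

\subsection{Proof of Theorem \ref{thcrit}}
\label{parproof}

Let $X$ be as in Lemma~\ref{lemresol}. The formation of $W/\Gamma$ and the description \eqref{eqRes} are compatible with extensions of~$k$. Since $S/\Gamma$ is $k$-rational, (i) follows from Proposition~\ref{propY}~(i), and (iii) follows from Lemma~\ref{lemunirat}.

To prove (ii), we extend all scalars to $L$ and omit $L$ from the notation. Let $\gamma\in H^3_\nr(Y)$ be as in Proposition~\ref{propY}~(ii). Choose a dense open subset $X^0\subset X$ that maps isomorphically onto an open subset of $W/\Gamma$, and whose inverse image $W^0\subset W$ is a $\Gamma$-torsor over $X^0$. Let $\pi:W^0\to X$ be the resulting \'etale morphism, and let $Z\subset X\times W$ be the closure of its transposed graph. As $Z$ is contained in $X\times_{W/\Gamma}W$, it is finite over~$X$. It is thus a finite correspondence from $X$ to $W$, and Theorem~\ref{thnr}~(ii) allows us to set
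\[
\delta=Z^*\pr_1^*\gamma\in H^3_\nr(X).
\]
The composed correspondence $Z\circ\pi$ from $W^0$ to $W$ is the sum of the graphs of the elements of $\Gamma$. Hence $\pi^*\delta$ is the restriction to $W^0$ of $\sum_\sigma\pr_\sigma^*\gamma$.

Suppose that $\delta$ comes from a class $\delta_0\in H^3(L)$. By Theorem~\ref{thnr}~(i), we then have
\begin{equation}
\label{eqsum}
\sum_{\sigma\in\Gamma}\pr_\sigma^*\gamma=\delta_0\quad\text{in }H^3_\nr(W).
\end{equation}
Let $\iota:Y\to W$ be the morphism such that $\pr_1\circ\iota$ is the identity and $\pr_\sigma\circ\iota=\varepsilon\circ\sigma\circ\rho$ for $\sigma\neq1$. As $\varepsilon^*\gamma=0$, applying $\iota^*$ to \eqref{eqsum} shows that $\gamma=\delta_0$ in $H^3_\nr(Y)$. But then $\gamma=\rho^*\varepsilon^*\gamma=0$, a contradiction. Thus $\delta$ does not come from $H^3(L)$, and Theorem~\ref{thnr}~(iii) completes the proof.\qed

\section{A Brauer class on a surface}
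\label{sec3}

In this section, the field $k$ is still separably closed. In particular, it contains $\overline{\F}_p$.

\subsection{Main statement}

Set $(q,r)=(p,2)$ if $p$ is odd, and $(q,r)=(4,3)$ if $p=2$. Fix $t\in k^*$ and $e\geq1$. Set $d=p^{e-1}$ and choose an integer $m>2d$ prime to $p$.

\begin{thm}
\label{thsurf}
There exist a smooth projective connected surface $S$ over $k$, a faithful action on $S$ of a cyclic group $\Gamma$ of order $mr$, and an Azumaya algebra $\sA$ on~$S$ whose generic fibre is a cyclic algebra of degree $p$, such that:
\begin{enumerate}[(i)]
\item the surface $S/\Gamma$ is $k$-rational;
\item for every field extension $L/k$, the class of $\sA$ vanishes in $\Br(S_L)$ if and only if $t\in L^{p^e}$.
\end{enumerate}
\end{thm}

The surface $S$ will dominate the $x$-line, and the generic fibre of $\sA$ will be
\[
\beta=[tx^d,x).
\]

\subsection{The class $\beta$ on the line}

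\begin{lem}
\label{lemline}
Let $L/k$ be a field extension. The following are equivalent:
\begin{enumerate}[(i)]
\item $t\in L^{p^e}$;
\item $\beta=0$ in $\Br(L(x))$;
\item $\beta$ lies in the image of $\Br(L(x^m))\to\Br(L(x))$.
\end{enumerate}
\end{lem}

\begin{proof}
If $t=s^{pd}$, then $\beta=[s^px,x)=[s^px,s^px)=0$ by \eqref{relations}. Thus (i) implies~(ii), which obviously implies~(iii).

Assume (iii). Then $\beta$ is invariant under $x\mapsto\zeta x$ for all $\zeta\in\mu_m(k)$. As $\zeta$ is a $p$-th power, this means that $\beta=[\zeta^dtx^d,x)$. We have $\sum_\zeta\zeta^d=0$ since $0<d<m$. Summing over $\zeta$ gives $m\beta=0$, hence~(ii).

Finally, assume that (i) fails. Write $t=s^{p^i}$ with $s\in L\setminus L^p$ and $0\leq i\leq e-1$. Then $\beta=[sx^j,x)$, where $j=p^{e-1-i}$. We show that $\beta$ does not vanish over $L(\!(1/x)\!)$. Let $E$ be the \'etale algebra over this field defined by $w^p-w=sx^j$.

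If $j>1$, the element $w'=x^{-j/p}w$ satisfies $w'^p-x^{-(p-1)j/p}w'=s$. Hence $E$ is a field with residue field $L(s^{1/p})$. The valuation of a norm from $E$ is then divisible by~$p$, and $x$ is not a norm.

If $j=1$, then $E$ is a totally ramified field extension of degree $p$, and $\beta=-[sx,s)$ by \eqref{relations}. A unit that is a norm from $E$ has its residue class in~$L^p$. So $s$ is not a norm.
\end{proof}

\subsection{Two curves}

Let $G$ be the additive group of $\F_q$. The group $\mu_r\subset\F_q^*$ acts on $G$ by multiplication, and we set $H=G\rtimes\mu_r$. We will use the Deuring--Shafarevich formula \cite[Corollary~1.8]{Cre84}: if $B\to\bP^1$ is a connected Galois cover of smooth projective curves over $\overline{\F}_p$ whose degree $N$ is a power of $p$, with ramification indices~$e_b$, then the $p$-rank of $B$ is $1-N+\sum_{b\in B}(e_b-1)$.

\begin{lem}
\label{lemD}
There exist a smooth projective connected curve $D$ over $k$ with ordinary Jacobian and a faithful action of $H$ on $D$, such that $G$ acts freely and $D/H\simeq\bP^1_k$.
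\end{lem}

\begin{proof}
We may assume that $k=\overline{\F}_p$. If $p$ is odd, let $D$ be an ordinary elliptic curve. We let $G$ act through translations by the $p$-torsion points, and $\mu_2$ by $\pm1$.

If $p=2$, let $\omega$ be a primitive cube root of unity, and let $D$ be the cover of the $v$-line defined by
\[
w_i^2+w_i=\frac1{1+\omega^iv}\qquad(i\in\Z/3).
\]
It is Galois with group $(\Z/2)^3$. It is branched at the three points $v=\omega^{-i}$, and the inertia groups are generated by the three basis vectors. There are $12$ ramification points, each with different exponent $2$. The genus and the $2$-rank of $D$ are thus both equal to~$5$. The subgroup $G\subset(\Z/2)^3$ of vectors with sum zero acts freely. Together with the automorphism $v\mapsto\omega v$, $w_i\mapsto w_{i+1}$, it generates a group isomorphic to~$H$. The function field of $D/G$ is $k(v,w)$, where $w=w_0+w_1+w_2$ satisfies $w^2+w=1/(1+v^3)$. That of $D/H$ is therefore $k(v^3,w)=k(w)$.
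\end{proof}

Our second curve is the smooth projective model $C$, defined over $\overline{\F}_p$ and viewed over $k$, of the curve
\[
y^q-y=x^m.
\]
The group $G$ acts on $C$ by translating $y$. The quotient map $x:C\to\bP^1_k$ is \'etale above $\bA^1_k$ and totally ramified above~$\infty$. Hence $C$ has $p$-rank $0$.

\subsection{The surface}
\label{parS}

The diagonal action of $G$ on $C\times D$ is free. The quotient
\[
S=(C\times D)/G
\]
is therefore a smooth projective connected surface. It comes with a morphism $x:S\to\bP^1_k$.

Let $\Gamma=\mu_{mr}(k)$. We let $\zeta\in\Gamma$ act on $C$ by $(x,y)\mapsto(\zeta x,\zeta^my)$, and on $D$ through the element $\zeta^m\in\mu_r\subset H$. On both curves, $\zeta$ normalizes $G$ and induces on it the multiplication by $\zeta^m$. We obtain an action of $\Gamma$ on $S$, which is faithful since it is faithful on the function~$x$.

The subgroup $\mu_m(k)\subset\Gamma$ acts trivially on $D$, and the quotient of $C$ by this subgroup is the $y$-line. Hence $S/\Gamma=(\bP^1_k\times D)/H$. The generic fibre of $S/\Gamma\to D/H\simeq\bP^1_k$ is a form of the projective line, on which $y=\infty$ defines a rational point. This proves that $S/\Gamma$ is $k$-rational.

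\begin{prop}
\label{propunram}
The class $\beta\in\Br(k(S))$ belongs to $\Br(R)$ for every local ring $R$ of $S$ at a point of codimension $1$.
\end{prop}

\begin{proof}
We have $\beta=\theta(tx^{d-1}dx)$. If $x\in R$, we conclude by Lemma~\ref{lemregular}.

Otherwise $z=1/x$ lies in the maximal ideal of $R$. Set $h=tz^{m-d}$. Then
\[
x^m\,dh=x^d\,dt-(m-d)\,tx^{d-1}dx=d(tx^d)-m\,tx^{d-1}dx,
\]
so that $\theta(x^mdh)=-m\beta$. On the other hand,
\[
x^m\,dh=x^m\,\frac{d(1+h)}{1+h}+\eta,\qquad\text{where }\eta=\frac{x^mh\,dh}{1+h}.
\]
As $m>2d$, the form
\[
\eta=\frac{t}{1+h}\big(z^{m-2d}\,dt+(m-d)\,tz^{m-2d-1}\,dz\big)
\]
comes from $\Omega^1_R$, and $\theta(\eta)\in\Br(R)$ by Lemma~\ref{lemregular}. Since $m$ is prime to $p$, it remains to show that $[x^m,1+h)\in\Br(R)$.

The function $w=y+y^p+\dots+y^{q/p}$ satisfies $w^p-w=x^m$. The Artin--Schreier extension of $k(S)$ defined by $x^m$ is thus contained in $k(C\times D)$. As $C\times D\to S$ is \'etale, this extension comes from a $\Z/p$-torsor over $S$. As $1+h\in R^*$, the algebra $[x^m,1+h)$ extends to a cyclic Azumaya algebra over $R$.
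\end{proof}

\begin{prop}
\label{propkernel}
For every extension $L/k$, the kernel of $\Br(L(x))\to\Br(L(S))$ is contained in the image of $\Br(L(x^m))$.
\end{prop}

\begin{proof}
Set $F_0=L(x^m)$ and $F=L(x)$. The extension $L(y)/F_0$ is Galois with group~$G$, and $L(C)=L(y)\otimes_{F_0}F$. Let $D'$ be the smooth projective curve over $F_0$ obtained by dividing $D_{L(y)}$ by the diagonal action of $G$. The generic fibre of $x:S_L\to\bP^1_L$ is $D'_F$. The Picard scheme $P=\bPic_{D'/F_0}$ satisfies
\[
P(F_0)=\bPic_{D/k}(L(y))^G\qquad\text{and}\qquad P(F)=\bPic_{D/k}(L(C))^G.
\]
Over any field, a homomorphism from an abelian variety of $p$-rank $0$ to an ordinary abelian variety is zero. Every morphism from $C_L$ to $(\bPic_{D/k})_L$ is therefore constant. In other words, $\bPic_{D/k}(L(C))=\bPic_{D/k}(L)$. It follows that $P(F_0)=P(F)$.

The Hochschild--Serre spectral sequence yields an exact sequence
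\[
P(F)\to\Br(F)\to\Br(D'_F),
\]
compatible with the analogous sequence over $F_0$. As $\Br(D'_F)$ injects into $\Br(L(S))$, an element of $\Br(F)$ that vanishes over $L(S)$ comes from $P(F)=P(F_0)$, hence from~$\Br(F_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thsurf}]
Assertion (i) was checked in \S\ref{parS}. Let $\sA$ be a maximal $\sO_S$-order in the $k(S)$-algebra $[tx^d,x)$. By Proposition~\ref{propunram}, it is Azumaya in codimension $1$. Being reflexive on a regular surface, it is locally free, and it is therefore Azumaya everywhere (see \cite[\S7]{AG60} or \cite[II, \S2]{Gro68}). Its class vanishes in $\Br(S_L)$ if and only if $\beta$ vanishes in $\Br(L(S))$. By Proposition~\ref{propkernel} and Lemma~\ref{lemline}, this happens if and only if $t\in L^{p^e}$.
\end{proof}

\section{Rationality and purely inseparable extensions}
\label{sec4}

\subsection{Separably closed fields}

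\begin{thm}
\label{thsep}
Let $k$ be a separably closed field, let $t\in k^*$ and let $e\geq1$. There exists a smooth projective separably $k$-unirational variety $X$ such that, for every extension $L/k$:
\begin{enumerate}[(i)]
\item if $t\in L^{p^e}$, then $X_L$ is $L$-rational;
\item if $t\notin L^{p^e}$, then $H^3(L)\to H^3_\nr(X_L)$ is not surjective, and $X_L$ is not universally $\CH_0$-trivial.
\end{enumerate}
If $e=1$, one can choose $X$ of any dimension $\geq9p^2+2$.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thcrit} to the triple $(S,\Gamma,\sA)$ given by Theorem~\ref{thsurf}, noting that $mr$ is prime to $p$. The resulting variety has dimension $mrp^2+2$. If $e=1$, we may take $m=3$ when $p\neq3$ and $m=4$ when $p=3$, so that $mr\leq9$. Higher dimensions are obtained by taking products with projective spaces.
\end{proof}

Theorem~\ref{mainA} is the case where $e=1$ and $t\notin k^p$.

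\subsection{Arbitrary fields}

\begin{thm}
\label{thfield}
Let $l/k$ be a finite purely inseparable field extension. There exists a smooth projective separably $k$-unirational variety $X$ which is $l$-rational, and such that $l$ embeds over $k$ in every extension $L/k$ for which $X_L$ is universally $\CH_0$-trivial.
\end{thm}

\begin{proof}
Write $l=k(t_1^{1/p^{e_1}},\dots,t_N^{1/p^{e_N}})$ with $t_i\in k^*$ and $e_i\geq1$. Let $X_i$ be the variety over $k_\s$ that Theorem~\ref{thsep} associates with $(t_i,e_i)$. The product $X_1\times\dots\times X_N$ is separably $k_\s$-unirational, and it is rational over the field $l\otimes_kk_\s$. For a large enough finite subextension $k'$ of $k_\s/k$, it therefore descends to a smooth projective variety $X'$ over $k'$ which is separably $k'$-unirational and is rational over $l'=l\otimes_kk'$. We set $X=\Res_{k'/k}(X')$. This variety is smooth, projective and separably $k$-unirational, and $X_l=\Res_{l'/l}(X'_{l'})$ is $l$-rational.

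Assume that $X_L$ is universally $\CH_0$-trivial, and choose a $k$-embedding of $k_\s$ in~$L_\s$. For each $i$, the variety $X_{k_\s}$ is the product of $X_i$ and of a non-empty smooth variety, which has a $k_\s$-point. The projection $X_{L_\s}\to(X_i)_{L_\s}$ thus has a section, so $(X_i)_{L_\s}$ is universally $\CH_0$-trivial. By Theorem~\ref{thsep}, we have $t_i^{1/p^{e_i}}\in L_\s$. Being both separable and purely inseparable over $L$, this element lies in~$L$. Hence $l$ embeds in~$L$.
\end{proof}

This proves the implications (iv)$\Rightarrow$(i)$\Rightarrow$(ii) of Theorem~\ref{mainB}. The remaining implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) hold for all smooth projective varieties.

\subsection{Families}

In characteristic $0$, a smooth projective family of rational varieties over an integral base becomes birationally trivial after a dominant \'etale base change. In characteristic $p$, it may be necessary to use the Frobenius morphism.

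\begin{cor}
\label{corfam}
Let $\kappa$ be an algebraically closed field of characteristic $p$. There exist a dense open subset $U\subset\bA^1_\kappa$ and a smooth projective morphism $\mathcal X\to U$ with rational geometric fibres that has the following property. If $V$ is a smooth connected variety over $\kappa$ and $\phi:V\to U$ is dominant, then the generic fibre of $\mathcal X\times_UV\to V$ is rational if $d\phi=0$, and is not stably rational if $d\phi\neq0$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thfield} to $\kappa(t^{1/p})/\kappa(t)$. Spread out $X$, together with an isomorphism between dense open subsets of $X_{\kappa(t^{1/p})}$ and of an affine space. It remains to note that $\phi^*t$ is a $p$-th power in $\kappa(V)$ if and only if $d\phi=0$.
\end{proof}

\begin{rems}
(i) The variety $X$ of Theorem~\ref{thfield} has a $k$-point, since it is projective and $k$-unirational. If $l\neq k$, it is rational over the perfect closure of $k$, but it is not retract rational over any separable extension of $k$, algebraic or not. This applies for instance to all global and local fields of characteristic $p$.

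(ii) We have not tried to minimize the dimension. Surfaces are excluded by \cite{Coo88} and \cite[Proposition~4.16]{BW23}. We do not know whether every smooth projective $\ok$-rational threefold is $k_\s$-rational, nor whether the varieties of Theorem~\ref{mainA} can be chosen of dimension independent of $p$.
\end{rems}

\end{document}
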